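# Surfaces of nonconstant curvature all of whose curves of geodesic curvature one are closed

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bryant asked whether a surface on which all curves of one fixed nonzero geodesic curvature are closed must have constant Gauss curvature. We show that the answer is no. Every round sphere and projective plane, of any radius, and every flat torus and Klein bottle, is a $C^\infty$ limit of real-analytic counterexamples.

## 1. Introduction

Darboux [7] stated that a surface has constant Gauss curvature if, for every large $k$, all its curves of geodesic curvature $k$ are closed. The following question of R. Bryant was recorded by Herreros [8, Question 1].

> Are surfaces of constant Gauss curvature the only surfaces for which all curves of a fixed constant nonzero geodesic curvature are closed?

For geodesics the answer is no, by Zoll [15]. For nonzero curvature, the previous results were rigidity theorems.

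- Herreros [8] excluded perturbations of a constant curvature metric supported in a small region.
- Asselle and Lange [4] proved rigidity in positive genus when all energy levels are periodic. Asselle and Benedetti [2] proved it on all closed oriented surfaces under the Zoll condition along a sequence $k\to\infty$.
- Junior and Miranda [9, Theorem A] proved that, for almost every $k$, the unit sphere is locally rigid among metrics of the same area.

Nontrivial examples were known when the prescribed curvature may be a nonconstant function on the surface. They are due to Asselle–Benedetti [1] and Asselle–Benedetti–Berti [3] on the torus, and to Bohr–Paternain [5] in every genus.

By scaling we take $k=1$. Say that a metric has **property (Z)** if, in the universal cover, every curve of geodesic curvature $1$ is a simple closed curve, with length depending continuously on the initial condition.

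**Theorem.** *Let $g_0$ be a metric of constant curvature $K\ge0$ on a closed surface. Every $C^\infty$-neighbourhood of $g_0$ contains uncountably many pairwise non-isometric real-analytic metrics of nonconstant curvature with property (Z). On the sphere they are positively curved metrics of revolution.*

So Bryant's question has a negative answer, even for analytic convex surfaces. Since the size of the surface is arbitrary, no single value of $k$ suffices in Darboux's statement, however large. Moreover, the area constraint in [9, Theorem A] cannot be dropped for any $k$. We do not settle the case of negative Euler characteristic.

**Method.** For metrics with a Killing field, (Z) reduces to the constancy of an action function, as in [1, 3]. With a constant magnetic field the linearized equation has small divisors. We parametrize the metric by a rotation number $r$ and a conjugacy $G$. In these variables the linearized operator is, after explicit changes of weight, a diagonal operator plus a remainder of order $-3/2$. This gain exactly compensates the small divisors when $r$ lies in a suitable Cantor set. We then bifurcate from zeros of the Bessel function $J_2$ and of second derivatives of Legendre polynomials.

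The Newton scheme with approximate inverses is classical [14], as is bifurcation along Cantor sets [6]. Standard facts on special functions are taken from [10, 12].

## 2. The equation

We treat two cases together.

- **Flat case:** $H(t)=t$, $r\ge2$, and $\rho=r^{3/2}$.
- **Spherical case:** $H(t)=\sin t$, $r$ lies in a fixed compact interval $I\subset(0,\pi/2)$, and $\rho=1$. We write $\kappa=\cos r$ and $S=\sin r$.

A constant is *uniform* if it is absolute in the flat case and depends only on $I$ in the spherical case.

Let $\Omega_\sigma=H(\{|\operatorname{Im}t|<\sigma\})$. This is a strip or an ellipse, so it is convex. Call $G=\mathrm{id}+U$ *admissible on $\Omega_\sigma$* if $U$ is odd and holomorphic, is $2\pi$-periodic (flat case) or vanishes at $\pm1$ (spherical case), and satisfies
$$|U|_\sigma:=\sup_{\Omega_\sigma}|U'|<1/4 .$$

For $z=H(t)$ and $y=H(\tau)$ put $z_\pm=H(t\pm r)$ and $y_\pm=H(\tau\pm r)$. Define $x,a,f,c,w$ by
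$$x\pm a=G(z_\pm),\qquad f=a^2,\qquad c=G(y),\qquad w=x-c. \tag{1}$$
In the spherical case $t\mapsto\pi-t$ exchanges $z_\pm$, so symmetric expressions in $z_\pm$ are holomorphic functions of $z$. For $G=\mathrm{id}$ we write $f=f_0$. Then $(x,f_0)=(z,r^2)$ in the flat case, and $(x,f_0)=(\kappa z,S^2(1-z^2))$ in the spherical case.

Write $G[\cdot,\cdot]$ for divided differences. They lie within $1/4$ of $1$, and we use principal branches for their powers. Put
$$A=G[z_+,z_-],\qquad D=G[z_+,y]\,G[z_-,y],\qquad Q=(z_+-y)(y-z_-).$$
Then
$$f=A^2f_0,\qquad f-w^2=QD .$$
Explicitly, $Q=r^2-(z-y)^2$ or $Q=S^2-z^2-y^2+2\kappa yz$. By symmetry, $Q=(y_+-z)(z-y_-)$.

Let $R_0=\sqrt{-Q}$ be the branch cut along $[y_-,y_+]$ with $R_0\sim z$ at infinity. Put $R=R_0\sqrt D$, so that $R^2=w^2-f$. Define
$$F(G)(y)=\frac{\rho}{2\pi i}\oint\frac{R\,dx}{f}. \tag{2}$$
The contour lies in $\Omega_\sigma$ and surrounds the cut. In the spherical case it also surrounds $[-1,1]$. The function $F(G)$ is even and holomorphic on $\Omega_\sigma$, and periodic in the flat case. The residue at infinity shows that $F(\mathrm{id})$ is constant.

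Now let $G$ be real and close to $\mathrm{id}$. We use $x$ as a coordinate and consider
$$g_G=\frac{dx^2}{f(x)}+f(x)\,d\Theta^2,$$
which has Gauss curvature $-f_{xx}/2$. In the flat case this is a metric on $\mathbb R^2$, $2\pi$-periodic in $x$.

In the spherical case $|x|\le\xi:=G(\kappa)$, and we put $\Theta=2\theta/|f_x(\xi)|$ with $\theta\in\mathbb R/2\pi\mathbb Z$. Then
$$g_G=\alpha_1(z)\frac{dz^2}{1-z^2}+\alpha_2(z)(1-z^2)\,d\theta^2,$$
where $\alpha_1,\alpha_2$ are even, analytic, and equal at $\pm1$. Thus $g_G$ is an analytic, antipodally invariant metric on $S^2$. As $G\to\mathrm{id}$ it converges smoothly to the round metric of radius $\cot r$.

Collapsing the contour in (2) gives, for real $y$ (with $|y|\le 1$ in the spherical case),
$$F(G)=-\frac\rho\pi\int\frac{\sqrt{(f-w^2)_+}}{f}\,dx+\left\{\frac{2\max(\xi,|c|)}{f_x(\xi)}\right\}. \tag{3}$$
The term in braces occurs only in the spherical case. It is the sum of the residues $|\xi\mp c|/f_x(\xi)$ at $z=\pm1$.

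**Lemma 1.** *If $G$ is real and sufficiently close to $\mathrm{id}$, and $F(G)$ is constant, then $g_G$ has property (Z).*

*Proof.* Along a unit-speed curve of geodesic curvature $1$ we have $(f\dot\Theta)^{\cdot}=\dot x$. Hence $f\dot\Theta=x-c$ for a constant $c$, and $\dot x^2=f-w^2=QD$. In the spherical case $|c|\le1$, and we first assume $|c|\ne\xi,1$.

Then $x$ oscillates between two simple zeros of $QD$, with period
$$T(c)=2\int\frac{dx}{\sqrt{QD}} .$$
During one period, $\Theta$ increases by
$$2\int\frac{w\,dx}{f\sqrt{f-w^2}}=\frac{d}{dc}\,2\int\frac{\sqrt{f-w^2}}{f}\,dx .$$
By (3) this vanishes, except in the spherical case with $|c|>\xi$, where $\theta$ changes by $\pm2\pi$. So the curve closes at time $T(c)$.

The function $T$ extends continuously to all $c$ and is close to its unperturbed value. The excluded initial conditions are nowhere dense, so every curve closes at time $T(c)$. It is $C^1$-close to an unperturbed circle traversed once, and is therefore simple. ∎

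## 3. The linearized operator

Let $\Delta v(t)=v(t+r)-v(t-r)$, and define
$$m=A^{-3/2}G'(z_+)G'(z_-),\qquad K_G=(2w^2-f)\,A^{-3/2}\,G'(y)^{1/2}D^{-1/2}.$$
Let $\omega=r\,dz$ in the flat case and $\omega=S(\kappa^2-z^2)\,dz$ in the spherical case. Put
$$\mathcal T_G\psi(y)=-\frac{\rho}{2\pi i}\oint\frac{K_G\,\psi\,\omega}{2f_0^2R_0}.$$

**Lemma 2.** *Write a variation $V$ of $G$ as $V\circ H=v\cdot(G\circ H)'$. Then*
$$DF(G)V=(G')^{-1/2}\,\mathcal T_G(m\,\Delta v)+F(G)'\,V/G' . \tag{4}$$
*Moreover, $K_G=K_{\mathrm{id}}$ on $\{Q=0\}$.*

*Proof.* The last term of (4) comes from the variation of $c$. At fixed $c$, the variation of $R\,dx/f$ is, up to an exact form,
$$-\frac{2w^2-f}{2f^2R}\,(\delta f\,dx-\delta x\,df).$$
With $p=G(z_+)$ and $q=G(z_-)$,
$$\delta f\,dx-\delta x\,df=a(\delta p\,dq-\delta q\,dp)=A\,G'(z_+)G'(z_-)\,\Delta v\,\omega. \tag{5}$$
This gives (4). If $y=z_\pm$, then $w^2=f$ and $D=G'(y)A$, so $K_G=fA^{-2}=f_0$. ∎

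Let $P_n$ be the Legendre polynomials. We will use Gegenbauer's product formula, for $i=0,1,2$:
$$\frac{\int_0^\pi P_n^{(i)}\big(\kappa y+S\sqrt{1-y^2}\cos\varphi\big)\sin^{2i}\varphi\,d\varphi}{\int_0^\pi\sin^{2i}\varphi\,d\varphi}=\frac{P_n^{(i)}(\kappa)P_n^{(i)}(y)}{P_n^{(i)}(1)}. \tag{6}$$

In the flat case put, for $j\ge1$,
$$e_j=\phi_j=\cos jz,\qquad \lambda_j=\tfrac12\sqrt r\,J_2(jr).$$
In the spherical case the index $j\ge2$ is always even, and
$$e_j=\frac{(1-z^2)^2P_j''(z)-S^4P_j''(\kappa)}{\kappa^2-z^2},\qquad\phi_j=P_j,\qquad\lambda_j=-\tfrac12SP_j''(\kappa).$$
Here $e_j$ is an even polynomial of degree $j$.

**Lemma 3.** *The function $\mathcal T_{\mathrm{id}}1$ is a uniformly bounded constant, and $\mathcal T_{\mathrm{id}}e_j=\lambda_j\phi_j$.*

*Proof.* In the flat case,
$$\mathcal T_{\mathrm{id}}\psi(y)=-\frac{\sqrt r}{2\pi}\int_0^\pi\psi(y+r\cos\varphi)\cos2\varphi\,d\varphi,$$
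and the claim is Bessel's integral.

In the spherical case, residues at infinity show that $\mathcal T_{\mathrm{id}}1=(1+\kappa^2)/(2S^3)$, and that the constant in the numerator of $e_j$ contributes nothing. View $z$ as the height function on the unit sphere. Then $\mathcal T_{\mathrm{id}}e_j(y)$ is $-1/(2S^3)$ times the mean of $(2w^2-f_0)P_j''(z)$ over a circle of radius $r$ centred at height $y$.

In polar coordinates about the centre, $\partial_rz=w/S$. Therefore
$$(2w^2-f_0)P_j''(z)=S^2\big(2\partial_r^2+j(j+1)\big)P_j(z).$$
By (6) with $i=0$ and Legendre's equation, the mean is $S^4P_j''(\kappa)P_j(y)$. ∎

If $\psi\circ H=\sum\hat\psi_ne^{int}$, put
$$\langle\psi\rangle=\hat\psi_0,\qquad\|\psi\|_{\sigma,s}=\sum_n|\hat\psi_n|(1+|n|)^se^{\sigma|n|}.$$
For $s\ge0$ these are algebra norms. In the spherical case they are weighted $\ell^1$ norms of the coefficients in the Chebyshev basis $T_n$.

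**Lemma 4** (spherical case). *Let $0<\sigma\le1$ and $s\in\{0,3/2\}$.*

*(a) For $z_0\in[-1,1]$, the map $\psi\mapsto\psi[z,z_0]$ has norm at most $C\sigma^{-2}$ for $\|\cdot\|_{\sigma,s}$.*

*(b) For $i=0,1,2$, the norm $\|\sum_{n\ge i}c_nP_n^{(i)}\|_{\sigma,s}$ is within a factor $C\sigma^{-3}$ of $\sum|c_n|(1+n)^{s+i-1/2}e^{\sigma n}$.*

*Proof.* Let $C_n^\lambda$ be the Gegenbauer polynomials. Part (a) follows from
$$T_n[z,z_0]=C^1_{n-1}(z_0)+2\sum_{0<k<n}C^1_{n-1-k}(z_0)T_k(z),\qquad |C_k^1(z_0)|\le k+1 .$$
For (b), $P_n^{(i)}$ is a fixed multiple of $C_{n-i}^\lambda$ with $\lambda=i+1/2$. Use $2T_n=C_n^1-C_{n-2}^1$ and the classical expansions
$$C_n^\lambda=\sum_{k=0}^n\frac{(\lambda)_k(\lambda)_{n-k}}{k!\,(n-k)!}T_{|n-2k|},\qquad C_n^1=\sum_{k\le n/2}\frac{(1-\lambda)_k(n-k)!\,(n-2k+\lambda)}{k!\,(\lambda)_{n-k+1}}C_{n-2k}^\lambda .$$
For $k\le n/2$ the coefficients are $O((1+k)^{\lambda-1}(1+n)^{\lambda-1})$ and $O((1+n-2k)(1+n)^{-\lambda})$, respectively. Summing against $e^{-2\sigma k}$ gives both inequalities. ∎

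The next estimate is the main analytic point. It gains $3/2$ derivatives with no loss of domain for $\psi$.

**Lemma 5.** *Let $0<\sigma,d\le1$. If $G$ is admissible on $\Omega_{\sigma+d}$, then*
$$\|(\mathcal T_G-\mathcal T_{\mathrm{id}})\psi\|_{\sigma,3/2}\le C(\sigma d)^{-C}\|\psi\|_{\sigma,0},$$
*with $C$ uniform. The operator depends holomorphically on $G$.*

*Proof.* Holomorphic dependence follows from the bound and the formula for the kernel.

*Spherical case.* The conic $Q=0$ is smooth. By Lemma 2, $K_G-K_{\mathrm{id}}=QB$ with $B$ holomorphic on $\Omega_{\sigma+d}^2$. For $y\in\Omega_{\sigma+d/2}$ and $z\in\partial\Omega_{\sigma+3d/4}$ we have $|Q|\ge d^4/C$. The maximum principle gives $|B|\le Cd^{-4}$ on $\Omega_{\sigma+d/2}^2$. Now
$$(\mathcal T_G-\mathcal T_{\mathrm{id}})\psi=\frac1{2S^3}\,\frac1{2\pi i}\oint\frac{R_0\,B\,(\kappa^2-z^2)\,\psi}{(1-z^2)^2}\,dz .$$
Expand $B$ in products $T_j(z)T_k(y)$, with coefficients $O(d^{-4}e^{-(\sigma+d/2)(j+k)})$. By the algebra property, it suffices to bound the operator
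$$\chi\longmapsto\frac1{2\pi i}\oint\frac{R_0\,\chi}{(1-z^2)^{2}}\,dz .$$

By Lemma 4(a), write $\chi=(1-z^2)^2\chi_1+\chi_2$ with $\chi_2$ a cubic polynomial and both norms controlled. The residue at infinity shows that $\chi_2$ contributes a polynomial of degree at most one, with controlled coefficients. For $\chi_1=P_n'$, formula (6) gives
$$\frac1{2\pi i}\oint R_0P_n'\,dz=-\frac{S^2}2(1-y^2)P_n'(y)\,\frac{P_n'(\kappa)}{P_n'(1)}.$$
The last quotient is $O(n^{-3/2})$ uniformly for $r\in I$. Lemma 4(b) finishes this case.

*Flat case.* Here all $O$-constants are at most $Cd^{-C}$, independently of $r$. Let $y\in\Omega_{\sigma+d/2}$, write $z=y+s$ with $-r\le s\le r$, and put $h=r-|s|$.

The quantities $w/r-s/r$, $A-1$ and $G[z_\pm,y]-1$ are $O((1+h)^{-1})$, and so are their first two $s$-derivatives. Hence
$$k(s):=\frac{K_G-K_{\mathrm{id}}}{r^2}=\big(G'(y)^{1/2}-1\big)\Big(\frac{2s^2}{r^2}-1\Big)+O\big((1+h)^{-1}\big), \tag{7}$$
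and $k',k''=O((1+h)^{-1})$. By Lemma 2, $k(\pm r)=0$, so $k=O(\min(1,h))$.

The function $b(s)=\sqrt r\,k(s)/\sqrt{r^2-s^2}$ therefore vanishes at $\pm r$ and satisfies $b'=O(h^{-1/2})$ and $b''=O(h^{-3/2})$. Integrate by parts once, and once more on the set $h\ge1/|n|$. This gives
$$\int_{-r}^rb(s)e^{ins}\,ds=O(|n|^{-3/2})\qquad(n\ne0).$$
For $n=0$ the integral is $O(1)$, because the first term of (7) integrates to zero.

Thus $\mathcal T_G-\mathcal T_{\mathrm{id}}$ sends $e^{inz}$ to $e^{iny}$ times a periodic holomorphic function that is $O((1+|n|)^{-3/2})$ on $\Omega_{\sigma+d/2}$. Cauchy's estimates give the claim. ∎

## 4. Solving the equation up to one coefficient

Fix an index $l$, with $l=1$ in the flat case, and a zero $r_0$ of $\lambda_l$. We first solve
$$E(G,\mu,\nu):=F(G)-\mu-\nu\,\phi_l\circ G=0,$$
where $\mu,\nu$ are constants. Afterwards we arrange $\nu=0$.

Let $X_\sigma$ consist of triples $(\psi,\dot\mu,\dot\nu)$ with $\psi$ even and $\|\psi\|_{\sigma,0}<\infty$. Let $Y_\sigma$ consist of pairs $(h,h_*)$ with $h$ even, $\|h\|_{\sigma,3/2}<\infty$ and $h_*\in\mathbb C$. Both carry the sum norm. Define
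$$L_G(\psi,\dot\mu,\dot\nu)=\Big(\mathcal T_G\psi-(G')^{1/2}(\dot\mu+\dot\nu\,\phi_l\circ G),\ \langle\psi/m\rangle\Big).$$
The operator $L_G$ need not map $X_\sigma$ into $Y_\sigma$, but $L_G-L_{\mathrm{id}}$ does, by Lemma 5.

Suppose that $\langle\psi/m\rangle=0$ and that $r/\pi$ is Diophantine. Dividing Fourier coefficients by $2i\sin nr$ gives an odd solution $v$ of $\Delta v=\psi/m$. In the spherical case $v$ is $\pi$-periodic. So $V\circ H=v\cdot(G\circ H)'$ defines an odd function $V$, periodic or vanishing at $\pm1$ as required. By (4),
$$DE\cdot(V,\dot\mu,\dot\nu)=(G')^{-1/2}\,h+E'\,V/G'\quad\text{whenever}\quad L_G(\psi,\dot\mu,\dot\nu)=(h,0). \tag{8}$$

**The unperturbed inverse.** Suppose that for some $0<\gamma<1$, a uniform $c_1>0$, and all $j\ne l$,
$$|\lambda_j|\ge c_1\gamma j^{-3/2}\quad\text{(flat)},\qquad|\lambda_j|\ge c_1\gamma j^{1/2}\quad\text{(spherical)}. \tag{9}$$
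For $h=h_0+\sum h_j\phi_j$ put
$$\psi=\psi_0+\sum_{j\ne l}\frac{h_j}{\lambda_j}e_j,\qquad\dot\mu=\psi_0\mathcal T_{\mathrm{id}}1-h_0,\qquad\dot\nu=-h_l, \tag{10}$$
with the constant $\psi_0$ determined by $\langle\psi\rangle=h_*$. This defines a right inverse $\mathcal M_0:Y_\sigma\to X_\sigma$ of $L_{\mathrm{id}}$, and
$$\|\mathcal M_0\|\le C\sigma^{-C}/\gamma \tag{11}$$
with $C$ uniform. In the flat case this is immediate. In the spherical case, Lemma 4 gives $\|e_j\|_{\sigma,0}\le C\sigma^{-C}j^{3/2}e^{\sigma j}$ and $\sum|h_j|\,j\,e^{\sigma j}\le C\sigma^{-C}\|h\|_{\sigma,3/2}$, which imply (11).

**An approximate solution.** Assume
$$\lambda_j(r_0)\ne0\quad(j\le20l,\ j\ne l),\qquad\sin nr_0\ne0\quad(1\le n\le20l). \tag{12}$$
For all $r$ near $r_0$ there are then real expansions
$$G_\varepsilon=\mathrm{id}+\sum_{i=1}^{20}\varepsilon^iU_i,\qquad\mu_\varepsilon=F(\mathrm{id})+\sum_{i=1}^{20}\varepsilon^i\mu_i,\qquad\nu_\varepsilon=\sum_{i=1}^{20}\varepsilon^i\nu_i,$$
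analytic in $r$, such that $E(G_\varepsilon,\mu_\varepsilon,\nu_\varepsilon)=O(\varepsilon^{21})$ on $\Omega_2$. The first terms are given by
$$U_1\circ H=v_1H',\qquad\Delta v_1=2(e_l-\langle e_l\rangle),\qquad\nu_1=2\lambda_l. \tag{13}$$

Indeed, let "polynomial" mean trigonometric polynomial in the flat case. Suppose that $U_k'$ is a polynomial of degree at most $kl$ for $k<i$. The error at order $\varepsilon^i$ is then an even polynomial of degree at most $il$. In the flat case this follows from translation invariance, and in the spherical case from evaluating (2) at infinity. Remove this error using (8) and (10) at $G=\mathrm{id}$. Only the divisors in (12) occur.

**Proposition 6.** *Fix $l,r_0$ satisfying (12), and $\sigma_0\in(0,1]$. Let $\delta>0$ be sufficiently small. Suppose that $|r-r_0|\le2\delta$ and $|\sin nr|\ge\delta^2/n$ for all $n\ge1$.*

*Let $\varepsilon$ range over a subinterval of $[-4\sqrt\delta,4\sqrt\delta]$. Suppose that $L_{G_\varepsilon}$ has a real right inverse $\mathcal M$, continuous in $\varepsilon$, of norm at most $\delta^{-2}$ from $Y_\sigma$ to $X_\sigma$ for all $\sigma\in[\sigma_0/2,\sigma_0]$.*

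*Then $E=0$ has a real solution $(G^*_\varepsilon,\mu^*_\varepsilon,\nu^*_\varepsilon)$, continuous in $\varepsilon$, with*
$$|G^*_\varepsilon-G_\varepsilon|_{\sigma_0/2}+|\nu^*_\varepsilon-\nu_\varepsilon|\le C|\varepsilon|^{13},$$
*where $C$ depends only on $l,r_0,\sigma_0$.*

*Proof.* Constants in this proof may depend on $l,r_0,\sigma_0$. Put
$$\eta=\delta^2,\qquad\sigma_n=\tfrac12\sigma_0(1+2^{-n}),\qquad d_n=\sigma_n-\sigma_{n+1}.$$
Starting from the approximate solution, we construct iterates $G^{(n)}$ admissible on $\Omega_{\sigma_n+d_n}$. Let $E_n$ be the error at step $n$, and let $\epsilon_n=\sup_{\Omega_{\sigma_n}}|E_n|$.

Assume that the iterates so far are close to the initial triple, and that $\|L_{G^{(n)}}-L_{G_\varepsilon}\|\le\eta/2$ for $\sigma_0/2\le\sigma\le\sigma_n$. Then
$$\mathcal M\big(1+(L_{G^{(n)}}-L_{G_\varepsilon})\mathcal M\big)^{-1}$$
is a right inverse of $L_{G^{(n)}}$ of norm at most $2/\eta$. Apply it to $\big(-(G^{(n)\prime})^{1/2}E_n,0\big)$ at width $\sigma_n-d_n/4$. Then solve $\Delta v=\psi/m$ at width $\sigma_n-d_n/2=\sigma_{n+1}+d_{n+1}$. Add the resulting $(V,\dot\mu,\dot\nu)$ to the iterate, and let $s_n=|V|_{\sigma_n-d_n/2}+|\dot\mu|+|\dot\nu|$.

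For $G$ admissible on $\Omega_{\sigma+d}$ and bounded $\mu,\nu$, the function $E$ is bounded by $Cd^{-C}$ on $\Omega_\sigma$ and depends holomorphically on $(G,\mu,\nu)$. Cauchy's estimates, (8) and Lemma 5 therefore give
$$s_n\le C^{n+1}\eta^{-2}\epsilon_n,\qquad\epsilon_{n+1}\le C^{n+1}\eta^{-4}\epsilon_n^2,\qquad\|L_{G^{(n+1)}}-L_{G^{(n)}}\|\le C^{n+1}s_n .$$
Since $\epsilon_0=O(\varepsilon^{21})=o(\eta^4)$, induction gives $\epsilon_n\le(2C^2)^{-n}\epsilon_0$. It follows that
$$\sum_nC^{n+1}s_n=O(\eta^{-2}\epsilon_0),$$
which is both $o(\eta)$ and $O(\varepsilon^{13})$. So the inductive assumptions persist, and the iterates converge uniformly in $\varepsilon$. ∎

## 5. Choosing the rotation number

The following is a variant of the nested interval construction of badly approximable numbers; compare [11]. It requires only finitely many nonresonance conditions at $r_0$.

**Lemma 7.** *For each $C_0$ there is $C_1$ with the following property. For $n\ge1$, let $Z_n$ consist of all the points $\pi k/n$, $k\in\mathbb Z$, together with at most one further point $\zeta_{k,n}$ for each $k$, where*
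$$|\zeta_{k,n}-\pi k/n|\le C_0/n^2 .$$
*Let $M\ge1$, and suppose that $r_0\notin Z_n$ for $n\le C_1M$. Then, for every sufficiently small $\delta>0$, uncountably many $r\in[r_0+\delta,r_0+2\delta]$ satisfy*
$$\operatorname{dist}(r,Z_n)\ge M\delta/n^2\qquad\text{for all }n\ge1 .$$

*Proof.* Divide all lengths by $\pi$. Put
$$\gamma=M\delta,\qquad b=\lfloor\gamma^{-3/5}\rfloor,\qquad\delta_j=\delta^2b^{-j},\qquad N_j=(\gamma b/\delta_j)^{1/2}.$$
Call a closed interval of length $\delta_j$ *good* if its distance from $Z_n$ is at least $\gamma/n^2$ for all $n\le N_j$.

*There is a good interval of length $\delta_0$.* Note that $N_0=o(1/\delta)$. For small $\delta$, the conditions with $n\le C_1M$ hold on all of $[r_0+\delta,r_0+2\delta]$. Take $C_1\ge\max(64,C_0+1)$. Each $n$ with $C_1M<n\le N_0$ excludes at most eight intervals of length $2\gamma/n^2$. Their total length is at most $32\gamma/(C_1M)\le\delta/2$. The remainder has at most $8N_0+1$ components, so one has length at least $\delta^2$.

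*Inductive step.* Divide a good interval $J$ of length $\delta_j$ into $b$ equal parts. For $n>N_j$ we have $\gamma/n^2<\delta_{j+1}$, so each point of $Z_n$ spoils at most four parts. It suffices to count the pairs $(k,n)$ with
$$N_j<n\le N_{j+1},\qquad\operatorname{dist}(k/n,J)\le(C_0+1)/n^2 .$$
Split the range of $n$ into $O(\log b)$ blocks contained in intervals $(N,2N]$. The fractions from one block lie in an interval of length $h$, where
$$N^2h\le\gamma b^2+2C_0+2=O(b^{1/3}).$$

Suppose first that they take at least two values. There are at most $1+4N^2h$ values. If one has reduced denominator $q$, then $1/(2Nq)\le h$, so it occurs at most $2N/q\le4N^2h$ times. The block contains $O(b^{2/3})$ pairs.

Suppose instead that they take a single value, with reduced denominator $q$. If $q>N_j$, it occurs at most $\sqrt b$ times. If $q\le N_j$, goodness gives $\gamma/q^2\le(C_0+1)/n^2$. Then $n/q=O(\gamma^{-1/2})$, and the block contains $O(b^{5/6})$ pairs.

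Thus $O(b^{5/6}\log b)$ parts are spoiled, and at least $b/2$ are good when $\delta$ is small. Iteration produces a Cantor set of solutions. ∎

## 6. The flat case

Here $l=1$, $\sigma_0=1$, and $r_0$ is a large zero of $J_2$. The $i$-th positive zero of $J_2$ is
$$\beta_i-\frac{15}{8\beta_i}+O(\beta_i^{-3}),\qquad\beta_i=(i+\tfrac34)\pi, \tag{14}$$
and $J_2(s)=\sqrt{2/(\pi s)}\,\big(\cos(s-5\pi/4)+O(1/s)\big)$, with the corresponding expansion for $J_2'$.

**Small divisors.** For $j\ge2$, include in $Z_{4j}$ the zeros $r\ge1$ of $J_2(jr)$. By (14), the constant $C_0$ in Lemma 7 is absolute.

For each fixed $n\ge1$, (14) shows that $\sin nr_0\ne0$ when $r_0$ is large. Likewise $J_2(jr_0)\ne0$ for each fixed $j\ge2$. Indeed, if $j$ times the $i$-th zero equalled the $i'$-th, with $i$ large, then $j\beta_i=\beta_{i'}$. The next term of (14) would then force $j=1$.

So for any fixed $M$, condition (12) and the hypothesis of Lemma 7 hold for all large $r_0$. Take $r$ from that lemma and put $\gamma=M\delta$. Since
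$$|\lambda_j|\ge C^{-1}j^{-1/2}\min\big(1,\,j\operatorname{dist}(r,Z_{4j})\big),$$
condition (9) holds. Also $|\sin nr|\ge\delta^2/n$ for small $\delta$.

**The coefficient $\nu_\varepsilon$.** Put $\Lambda(s)=J_1(s)/s$. Then $\Lambda'=-J_2/s$ and $\Lambda''+3\Lambda'/s+\Lambda=0$. Regarding $F(G)$ as a function of $c$, formula (3) gives (compare [3])
$$\int_0^{2\pi}F(G)\cos nc\,dc=-\rho\int_0^{2\pi}\Lambda(na(x))\cos nx\,dx. \tag{15}$$
By construction, $U_1=\sin t/\sin r$ and $U_2=b\sin2t$ for some $b$. From (1),
$$a(x)=r+\varepsilon\cos x+\varepsilon^2\big(\tfrac12\cot r+\alpha\cos2x\big)+O(\varepsilon^3),\qquad\alpha=b\sin2r-\tfrac12\cot r .$$
Equation (15) with $n=2$ gives $\alpha=-\Lambda''(2r)/(2\Lambda'(2r))$. With $n=1$ it gives
$$-\nu_\varepsilon/\rho=\Lambda'(r)\big(\varepsilon+O(\varepsilon^3)\big)+\Big(\tfrac12\Lambda''(r)(\cot r+\alpha)+\tfrac18\Lambda'''(r)\Big)\varepsilon^3+O(\varepsilon^4).$$
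At $r_0$ we have $\Lambda'=0$, $\Lambda''\ne0$ and $\Lambda'''=-3\Lambda''/r_0$. Hence, for $\varepsilon^2\le16\delta$,
$$\nu_\varepsilon=-\rho\Lambda''(r_0)\,\varepsilon\,\big(r-r_0-b_0\varepsilon^2+O(\delta^{3/2})\big),\qquad b_0=\frac3{8r_0}-\frac{\cot r_0+\alpha(r_0)}2. \tag{16}$$
As $r_0\to\infty$ we have $\cot r_0\to-1$, $\sin2r_0\to-1$ and $\alpha(r_0)\to1/2$. So $b_0\to1/4$, and $|U_1|_2$ and $|U_2|_2$ are bounded by absolute constants.

**The right inverse.** We must choose $M$ independently of $r_0$. For $\varepsilon$ small, depending on $r_0$, Lemma 5 and Cauchy's estimates give
$$L_{G_\varepsilon}-L_{\mathrm{id}}=\varepsilon L_1+L_2,\qquad\|L_1\|\le C,\quad\|L_2\|\le C\varepsilon^2,$$
with $C$ absolute. By translation invariance, the derivative of $\mathcal T_G$ at $\mathrm{id}$ in the direction $U_1$ sends $\cos jz$ into the span of $\cos(j\pm1)y$.

Let $\Sigma=\{j\ge2:\sqrt j\,|\lambda_j|<c_2\}$. Since $|\sin r|$ is close to $1/\sqrt2$, the asymptotics of $J_2$ show that $\Sigma$ contains no two consecutive integers, for a small absolute $c_2>0$ and all large $r_0$.

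Let $\Pi$ project onto the Fourier modes in $\Sigma$ and annihilate the scalar components. Then $\Pi L_1\Pi=0$, $\Pi\mathcal M_0=\mathcal M_0\Pi$, and $\|(1-\Pi)\mathcal M_0\|\le C$. Together with (11), this shows that $\mathcal K=\mathcal M_0(L_{G_\varepsilon}-L_{\mathrm{id}})$ satisfies
$$\|(1-\Pi)\mathcal K\|\le C|\varepsilon|,\qquad\|\Pi\mathcal K\|\le C|\varepsilon|/\gamma,\qquad\|\Pi\mathcal K\Pi\|\le C\varepsilon^2/\gamma .$$
In the equivalent norm $\|(1-\Pi)u\|+\sqrt\gamma\,\|\Pi u\|$, the norm of $\mathcal K$ is therefore at most
$$C\big(|\varepsilon|/\sqrt\gamma+\varepsilon^2/\gamma\big)\le C\big(4/\sqrt M+16/M\big).$$
Fix an absolute $M$ making this at most $1/2$. Then $(1+\mathcal K)^{-1}\mathcal M_0$ is a right inverse of $L_{G_\varepsilon}$. Its norm is $O(\gamma^{-3/2})$, which is at most $\delta^{-2}$ for small $\delta$.

Proposition 6 now applies, and $\nu^*_\varepsilon$ also satisfies (16). Since $\delta\le r-r_0\le2\delta$ and $b_0$ is close to $1/4$, the function $\nu^*_\varepsilon$ changes sign on $[\sqrt\delta,4\sqrt\delta]$. At a zero, $F(G^*_\varepsilon)$ is constant.

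## 7. The spherical case

For even $j\ge2$, the function $u_j(\theta)=\sin^{5/2}\theta\,P_j''(\cos\theta)$ solves
$$u''+\Big((j+\tfrac12)^2-\frac{15}{4\sin^2\theta}\Big)u=0,\qquad u'(\pi/2)=0,\qquad|u(\pi/2)|\asymp j^{3/2}.$$
It satisfies $|u_j|\le Cj^{3/2}$ on $(0,\pi)$ [12, §7.33]. Make the Prüfer substitution $u_j=\alpha_j\cos\vartheta_j$, $u_j'=(j+\frac12)\alpha_j\sin\vartheta_j$. Uniformly on compact subsets of $(0,\pi)$, it gives
$$\begin{gathered}|\alpha_j|\asymp j^{3/2},\qquad\alpha_j'/\alpha_j=O(1/j),\qquad\vartheta_j'=-(j+\tfrac12)+O(1/j),\\ \vartheta_j=(j+\tfrac12)\Big(\frac\pi2-\theta\Big)-\frac{15\cot\theta}{8j}+O(j^{-2}).\end{gathered} \tag{17}$$

### 7.1. The resonances

Fix $r_*=\pi(\frac12-\frac hq)$ in the interior of $I$, where $h$ is odd and $q$ is a power of $3$. Such points are dense in $I$. Let $l\to\infty$ through even integers such that $l+3$ is prime and $q\mid2l+1$. Dirichlet's theorem provides infinitely many.

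Since $(2l+1)h/q$ is an odd integer, (17) gives a zero of $\lambda_l$ of the form
$$r_0=r_*-\frac{15\cot r_*}{8l^2}+O(l^{-3}).$$
Separating the cases $nr_*\in\pi\mathbb Z$ and $nr_*\notin\pi\mathbb Z$, we find for large $l$ that
$$|\sin nr_0|\ge l^{-3}\qquad(1\le n\le l). \tag{18}$$

We exclude further resonances by Newton polygons, a classical tool for Legendre polynomials [13].

**Lemma 8.** *Fix an integer $N\ge3$. For large $l$ as above, $r_0/\pi$ is irrational, and $P_j''(\cos r_0)\ne0$ for all even $j\ne l$ with $2\le j\le l^{N-1}$.*

*Proof.* Up to a constant factor, $P_j''(z)=z^{j-2}\sum_{i=0}^{j/2-1}c_iz^{-2i}$, where
$$c_i=(-1)^i\,\frac{(j-2)(j-3)\cdots(j-1-2i)}{2^i\,i!\,\prod_{k=1}^i(2j+1-2k)} .$$
Let $p$ be a prime with $l+3\le p\le2l-1$, and put $i_p=(2l+1-p)/2$. For $j=l$, the valuation $v_p(c_i)$ is $0$ for $i<i_p$ and $-1$ for $i\ge i_p$. So $P_l''$ has a root $\zeta\in\overline{\mathbb Q}_p$ with $v_p(\zeta^{-2})=1/i_p$.

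For $p=l+3$ this reads $v_p(\zeta)=-1/(l-2)$. Hence $P_l''$ is irreducible over $\mathbb Q$, and $2\cos r_0$ is not an algebraic integer. In particular, $r_0/\pi$ is irrational.

Suppose that $P_j''(\cos r_0)=0$ with $j\le l^{N-1}$. Then $P_l''$ divides $P_j''$. Take a prime $p$ as above with $i_p\le l/N$, and the corresponding root $\zeta$. We have $\sum c_i\zeta^{-2i}=0$, where the $c_i$ now belong to $P_j''$.

The numerator of $c_i$ is divisible by $(i!)^2$. The product of odd numbers in its denominator has valuation at most $v_p(i!)+N$. Thus $v_p(c_i)\ge-N$, and all terms $c_i\zeta^{-2i}$ with $i\ge p$ have positive valuation.

At most one index $k<p$ satisfies $p\mid2j+1-2k$. The terms with $0<i<k$ have positive valuation, and the valuations increase strictly for $k\le i<p$. Since $c_0=1$ and the sum vanishes, such a $k$ exists and its term has valuation zero. Consequently $k=e\,i_p$, where $1\le e=-v_p(c_k)\le N$, and
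$$p^e\mid2j+1-e(2l+1-p). \tag{19}$$

By the prime number theorem, the number of available primes tends to infinity with $l$. So one value of $e$ occurs for $N+1$ of them. Their product exceeds $|2j+1-e(2l+1)|$ and divides it. Hence $2j+1=e(2l+1)$. Now (19) says $p^e\mid ep$, so $e=1$ and $j=l$. ∎

### 7.2. The bifurcation coefficient

**Lemma 9.** *As $l\to\infty$, $|\nu_2(r_0)|\asymp l^4$.*

*Proof.* Take $r=r_0$ and $P=P_l$. Put
$$W(x,f)=\frac2\pi\int_0^\pi P(x+\sqrt f\cos\varphi)\sin^2\varphi\,d\varphi,\qquad\Psi(\xi)=\int_{-1}^1\max(\xi,|c|)P(c)\,dc .$$
For an even function $f(x)$ close to $f_0$, with positive zero $\xi$, let
$$\mathcal J(f)=-\int_0^\xi W(x,f(x))\,dx+\frac{2\Psi(\xi)}{f_x(\xi)} .$$
Let $f_\varepsilon$ correspond to $G_\varepsilon$. Multiplying (3) by $P(c)$ and integrating over $[-1,1]$ gives
$$\mathcal J(f_\varepsilon)=\frac{2\nu_\varepsilon}{2l+1}+O(\varepsilon^{21}). \tag{20}$$
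Write $z=x/\kappa$, and put $g=(1-z^2)^2P''(z)$, $n=\kappa^2-z^2$ and $\beta=\langle e_l\rangle$. Then $e_l=g/n$. By (5) and (13),
$$f_\varepsilon=f_0+\varepsilon\,\frac{2S}\kappa\,(g-\beta n)+O(\varepsilon^2). \tag{21}$$

Integration by parts and (6) with $i=2$ give, identically in $\kappa$ and $z$,
$$W_f\big(\kappa z,(1-\kappa^2)(1-z^2)\big)=\frac{P''(\kappa)P''(z)}{8P''(1)} .$$
Differentiate in $\kappa$ and in $z$, and then use $P''(\kappa)=0$. Along $f=f_0$ this yields
$$W_f=0,\qquad W_{ff}=-\frac{\kappa P'''(\kappa)P''(z)}{16P''(1)\,n}.$$
Also $\Psi''=2P$ and $\Psi(1)=\Psi'(1)=0$. So $\Psi(\xi)$ is a multiple of $(1-\xi^2)^2P''(\xi)$, and $\Psi(\kappa)=0$.

It follows that the first variation of $\mathcal J$ at $f_0$ in a direction $\dot f$ is a multiple of $\dot f(\kappa)$. Now $\mathcal J$ vanishes on the family of unperturbed profiles obtained by varying $r$. The tangent to this family is $2Sn/\kappa$, which is nonzero at $x=\kappa$. Hence $d\mathcal J(f_0)=0$, and the quadratic Taylor term $\mathcal J_2$ satisfies $\mathcal J_2(n)=0$.

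Moreover, $\mathcal J_2(\dot f)$ equals $-\frac12\int_0^\kappa W_{ff}\dot f^2\,dx$ plus a quadratic form in $\dot f(\kappa)$ and $\dot f_x(\kappa)$. Since $g$ vanishes to second order at $x=\kappa$, the boundary terms cancel in $\mathcal J_2(g-\beta n)-\mathcal J_2(\beta n)$. From (20) and (21) we obtain
$$\nu_2=\frac{(2l+1)S^2P'''(\kappa)}{16P''(1)}\int_0^1gP''\,(e_l-2\beta)\,dz. \tag{22}$$
The prefactor has size $l\cdot l^{5/2}\cdot l^{-4}=l^{-1/2}$.

Put $z=\cos\theta$. Then $gP''\,|dz|=u_l^2\,d\theta$ and $e_l=u_l\,\chi(\theta)/(\theta-r_0)$. Here $\chi$ is bounded, is smooth on $(0,\pi/2]$, and has $\chi_0:=\chi(r_0)=\sqrt S/(2\kappa)$. By (17), on compact subsets of $(0,\pi/2]$,
$$u_l=\alpha\Big(\sin\big((l+\tfrac12)(\theta-r_0)\big)+O(|\theta-r_0|/l)\Big),\qquad|\alpha|\asymp l^{3/2}.$$
Near $\theta=0$ we have the bound $|u_l|\le C|\alpha|$.

The integrals of $\sin s/s$ and $\sin^3s/s$ over $\mathbb R$ are $\pi$ and $\pi/2$. By the Riemann–Lebesgue lemma,
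$$\int_0^{\pi/2}u_l^2\sim\frac\pi4\alpha^2,\qquad\beta=\frac2\pi\int_0^{\pi/2}e_l\sim2\alpha\chi_0,\qquad\int_0^{\pi/2}u_l^2e_l\sim\frac\pi2\alpha^3\chi_0 .$$
So the integral in (22) is asymptotic to $-\frac\pi2\alpha^3\chi_0$, which has size $l^{9/2}$. ∎

### 7.3. Solving the equation

Take $\sigma_0=1/l$. Lemma 4, (13) and (18) give $|U_1|_{2/l}\le l^C$ for $r$ near $r_0$, with $C$ independent of $l$.

By Lemma 5 and Cauchy's estimate, the derivative of $\mathcal T_G$ at $\mathrm{id}$ in the direction $U_1$ has norm at most $l^C$. The same holds for the other terms of $L_G$, whose derivatives involve only $U_1$, its derivative and divided differences, $P_l$ and $P_l'$. Thus
$$\|L_{G_\varepsilon}-L_{\mathrm{id}}\|\le l^C|\varepsilon|+O_l(\varepsilon^2).$$
By (11), there is $C_2$ independent of $l$ such that, whenever (9) holds and $\varepsilon$ is small enough,
$$\|(L_{G_\varepsilon}-L_{\mathrm{id}})\mathcal M_0\|\le l^{C_2}|\varepsilon|/\gamma\qquad(\sigma_0/2\le\sigma\le\sigma_0). \tag{23}$$

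Put $M=2l^{C_2}$. For even $j\ne l$, include in $Z_{4j+2}$ the zeros of $P_j''(\cos r)$ in a fixed compact neighbourhood of $I$ in $(0,\pi/2)$. By (17), these sets have the form required in Lemma 7, with uniform $C_0$. Also, for $r\in I$,
$$|\lambda_j|\ge C^{-1}j^{3/2}\min\big(1,\,j\operatorname{dist}(r,Z_{4j+2})\big).$$
Since $M$ is polynomial in $l$, Lemma 8 gives both (12) and the hypothesis of Lemma 7 for large $l$.

Fix such an $l$, let $\delta$ be small, and take $r$ from Lemma 7. Then (9) holds with $\gamma=M\delta$, and $|\sin nr|\ge\delta^2/n$. For $|\varepsilon|\le\delta$, the right side of (23) is at most $1/2$. A Neumann series gives a right inverse of $L_{G_\varepsilon}$ of norm $O_l(1/\delta)$. Proposition 6 applies, and
$$\nu^*_\varepsilon=\nu_1(r)\varepsilon+\nu_2(r)\varepsilon^2+O_l(\varepsilon^3).$$

Here $|\nu_1(r)|=2|\lambda_l(r)|\asymp l^{5/2}\delta$. By Lemma 9, the number $\varepsilon_*=-\nu_1/\nu_2$ satisfies $0<|\varepsilon_*|\le\delta/2$. For small $\delta$, the function $\nu^*_\varepsilon$ has opposite signs at $\varepsilon_*/2$ and $2\varepsilon_*$. At a zero between them, $F(G^*_\varepsilon)$ is constant.

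## 8. Proof of the Theorem

Fix one of the resonances $r_0$ used in Section 6 or 7. For every small $\delta$ and uncountably many $r\in[r_0+\delta,r_0+2\delta]$, we have found $G=G^*_\varepsilon$ with $F(G)$ constant and $0<|\varepsilon|\le4\sqrt\delta$. As $\delta\to0$, these $G$ converge to $\mathrm{id}$ on a fixed complex domain. By Lemma 1, the analytic metrics $g_G$ have property (Z).

**The curvature is not constant.** We have $f=f_0+\varepsilon f_1+O(\varepsilon^2)$ in every $C^k$ norm. In the flat case $f_1=2r\cos x$. In the spherical case $f_1$ converges, as $r\to r_0$, to the polynomial of degree $l+2$ in (21). In both cases $f_{xx}$ is nonconstant for small $\delta$.

**Different values of $r$ give non-isometric metrics.** It suffices to work on the universal cover. Since the curvature is nonconstant, the metric determines the Killing field $\partial_\Theta$ up to scale. It therefore determines the curve $a^2=f(x)$ up to dilation, and up to translation and reflection in $x$.

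In the flat case the scale is fixed by the minimal period $2\pi$ of $f$. In the spherical case the normalization is fixed by the evenness of $f$ and by $\max(x+a)=1$. In both cases $x\pm a=H(h(t\pm r))$, where $h$ is an increasing homeomorphism of $\mathbb R$ commuting with translation by $2\pi$. So the curve determines the homeomorphism $h(t-r)\mapsto h(t+r)$ up to conjugacy and inversion. Its translation number is $2r$.

**Every $g_0$ is a limit.** Suppose $K>0$. The resonances $r_0$ accumulate at every $r_*$, and the interval $I$ is arbitrary. The radii $\cot r_0$ are therefore dense in $(0,\infty)$. This proves the Theorem for spheres, and by antipodal invariance for projective planes.

Suppose $K=0$. In suitable Euclidean coordinates, all deck transformations have the form
$$(X,Y)\mapsto(X+kL,\ \pm Y+\text{const}),\qquad k\in\mathbb Z,$$
for a fixed $L>0$. Let $n$ be the integer nearest to $r_0L/2\pi$, and put $x=2\pi nX/L$ and $\Theta=Y/r_0$. Then $g_G$ descends to the surface. As $\delta\to0$ it converges smoothly to
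$$\Big(\frac{2\pi n}{r_0L}\Big)^2dX^2+dY^2,$$
and this metric converges to $g_0$ as $r_0\to\infty$. ∎
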